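\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\Ex}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\oa}{\overline{\mathbf{a}}}
\newcommand{\ob}{\overline{\mathbf{b}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
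\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\ANIS}{\textnormal{\textsc{Gap-Non-Int-Sim}}}

\title{Decidability of Non-Interactive Simulation via Resampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, elementary proof of the theorem of Ghazi, Kamath and Sudan that approximate non-interactive simulation is decidable. In this problem, Alice and Bob hold the two halves of arbitrarily many independent samples from a finite source $P$, and must produce, with no communication, a pair of outputs distributed nearly as a target $Q$.

We show that every protocol can be reproduced up to error $\delta$ with $O(k^4/(\alpha^8\delta^4))$ samples, where $\alpha$ is the least positive probability in $P$ and $k$ is the number of output pairs. Each player corrects the empirical distribution of a short sample so that it equals the true marginal, and then resamples from it a long input for the original protocol. The analysis consists of a telescoping sum and two second moment computations. It uses no invariance principle, regularity lemma, hypercontractivity or Gaussians. It covers every finite target, and gives a polynomial sample bound whose exponent does not depend on the source.
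\end{abstract}

\section{Introduction}

Suppose that Alice sees $x_1,\dots,x_n$ and Bob sees $y_1,\dots,y_n$, where the pairs $(x_i,y_i)$ are independent samples from a joint distribution $P$, and that each of them outputs one symbol. If $n$ is enormous, how few samples would have been enough to produce nearly the same joint distribution of outputs? A computable answer lets us decide by exhaustive search, up to any desired error, whether a given target $Q$ can be produced at all. This is the \emph{non-interactive simulation} problem. It grew out of the work of G\'acs and K\"orner \cite{GK73}, Wyner \cite{Wyn75} and Witsenhausen \cite{Wit75}; see Kamath and Anantharam \cite{KA16} for its history.

\paragraph{Motivation.}
Ghazi, Kamath and Sudan \cite{GKS16} gave the first computable answer, for $2\times2$ targets. They smooth the two strategies, isolate the influential coordinates by a regularity lemma, replace the other coordinates by Gaussians using the invariance principle \cite{MOO10,Mos10} and Borell's theorem \cite{Bor85}, and return to the source through a Berry--Esseen theorem. Along the way they learn what near-optimal strategies look like. Decidability asks for much less, namely a way to shrink a given strategy. It is natural to try to do this while treating the strategy as a black box.

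\paragraph{Bounding the Number of Samples: Previous Work and our Result.}
For a fixed source and error $\delta$, the bound of \cite{GKS16} is $\exp(\poly(1/\delta))$ samples. De, Mossel and Neeman \cite{DMN18} handled all finite targets, with an Ackermann-type bound. Ghazi, Kamath and Raghavendra \cite{GKR18} simplified the Gaussian part of that argument by a random projection, and obtained $\exp(\poly(k,1/\delta))$ samples for targets with $k$ output pairs. Both works keep the regularity lemma and the invariance principle.

Recently, Wang \cite{Wan26} proved a bound $C_P(k/\delta)^{A_P}$, with an exponent depending on the source. That paper treats binary targets by a Wright--Fisher diffusion and general targets by lifting moments to Gaussian space; both of its proofs use a regularity step and a simulation of Gaussians. In the quantum setting, Dong, Jiang, Qin, Yao and Zhou \cite{DJQYZ26} avoid Gaussian space for two-qubit states with maximally mixed marginals, by hashing the coordinates of low-degree approximations to the strategies.

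We prove the following from first principles (the formal statements are Theorems~\ref{thm:main} and~\ref{thm:main-lemma}).

\begin{theorem}[Informal]
For every finite source $P$, every protocol with $k$ output pairs is $\delta$-close in total variation to one that uses $O_P((k/\delta)^4)$ samples. Hence, given $P$, $Q$ and $\delta$, an algorithm with an explicit time bound either finds a protocol that is $\delta$-close to $Q$, or correctly reports that none is $\delta/2$-close.
\end{theorem}

The case of $2\times 2$ targets is the main theorem of \cite{GKS16}, with a better running time. The reduction itself takes about two pages (Sections~\ref{sec:resampling}--\ref{sec:seed}). It does not yield the description of near-optimal binary strategies by Gaussian thresholds that is found in \cite{GKS16,Wan26}.

\subsection{Proof Overview}

Let Alice and Bob have strategies $f$ and $g$ that expect $n$ samples, and give them only $m\ll n$ samples. For the moment, allow them shared randomness. A first attempt is the bootstrap \cite{Efr79}: they draw $n$ common random indices in $[m]$, and feed the corresponding samples to $f$ and $g$. This amounts to running the protocol on the empirical distribution of the $m$ samples, which is within about $1/\sqrt m$ of $P$. The attempt fails, because $f$ can detect this small error by counting the letters of its long input.

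Our main observation is that wrong marginals are the only obstacle. If two nearby sources have \emph{exactly} the same marginals, and one of them has maximal correlation bounded away from $1$, then no protocol tells them apart, however large $n$ is. Moreover, each player can repair his or her own marginal alone, by altering about a $1/\sqrt m$ fraction of the sample. After this repair, the bootstrap preserves correlations on average over the shared randomness.

It remains to fix the shared randomness. Since the repair depends only on the marginals, the statement just proved holds simultaneously for other sources built on these marginals. Applying it to two such sources gives the second moment bounds that we need.

Two earlier constructions are close to ours. In Gaussian space, \cite{GKR18} substitute $M\ba/\|\ba\|_2$ for the input, where $M$ is a shared Gaussian matrix, and prove mean and variance bounds for low-degree multilinear polynomials. On the uniform Boolean cube, one can substitute $(s_1a_{h(1)},\dots,s_na_{h(n)})$ for a random hash $h$ and random signs $s_i$; this is the classical model for the map in \cite{DJQYZ26}. In both cases the long input has the right distribution for each fixed $\ba$, thanks to a symmetry of the source. We follow the same plan of a shared random substitution. What we add is the repair step, which needs no symmetry, and an analysis that applies directly to bounded functions of any degree.

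\subsection{Roadmap of the paper}

Section~\ref{sec:prelim} has the definitions and the main theorem. Section~\ref{sec:overview} states the sample bound and deduces decidability from it. Sections~\ref{sec:resampling}, \ref{sec:average} and~\ref{sec:seed} carry out the three steps of the reduction, which Section~\ref{sec:together} combines. Section~\ref{sec:open} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

A \emph{source} is a finite probability space $(\calA\times\calB,\mu)$. Its marginals are $\mu_A$ and $\mu_B$, and letters of marginal probability zero are discarded. Strings are written in bold.
\begin{itemize}
\item $\alpha(\mu)$ is the least positive value of $\mu(x,y)$. Every marginal probability is at least $\alpha(\mu)$.
\item $\dTV(\mu,\mu')=\frac12\sum_z|\mu(z)-\mu'(z)|$.
\item For a real function $f$ on $\calA^n$, both $\Ex[f]$ and $\|f\|=\Ex[f^2]^{1/2}$ refer to $\mu_A^{\otimes n}$, and likewise on $\calB^n$. For a linear map, $\|\cdot\|$ is the corresponding operator norm.
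\item For real functions $f$ on $\calA^n$ and $g$ on $\calB^n$, their \emph{correlation} is $\ip{f,g}_\mu=\Ex[f(\bx)g(\by)]$, where $(\bx,\by)\sim\mu^{\otimes n}$. The number of samples is read off from the functions.
\item For $f:\calA^n\to\calU$ and $g:\calB^n\to\calV$, we write $\nu_{f,g}$ for the distribution of $(f(\bx),g(\by))$ under $\mu^{\otimes n}$.
\end{itemize}

\subsection{The non-interactive simulation problem}

We use the gap problem of \cite{GKS16}.

\begin{problem}[$\ANIS$]
The input is a source $(\calA\times\calB,\mu)$, a target distribution $\nu$ on a finite set $\calU\times\calV$, and $\delta>0$. Decide which of the following holds, given that one does.
\begin{enumerate}
\item[(i)] Some $n$, $f:\calA^n\to\calU$ and $g:\calB^n\to\calV$ satisfy $\dTV(\nu_{f,g},\nu)\le\delta$.
\item[(ii)] All such $n$, $f$ and $g$ satisfy $\dTV(\nu_{f,g},\nu)>8\delta$.
\end{enumerate}
\end{problem}

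We assume $\delta<1$, since otherwise (i) always holds. Running times count arithmetic operations and comparisons. For rational inputs, the bit complexity is polynomial in this count and the input length.

\begin{theorem}[Decidability of $\ANIS$]\label{thm:main}
Let $k=|\calU|\cdot|\calV|$ and $\alpha=\alpha(\mu)$. There is an algorithm that decides $\ANIS$ in time $\exp\exp(\poly(k,1/\delta,1/\alpha))$. In particular, for $|\calU|=|\calV|=2$, its running time is at most
\[
\exp\exp\exp\left(\poly\left(\frac1\delta,\ \log\frac1\alpha\right)\right).
\]
\end{theorem}

The bound in \cite{GKS16} is the displayed one with an additional argument $1/(1-\rho(\mu))$ in the polynomial, where $\rho(\mu)$ is defined next.

\subsection{Maximal correlation}

The \emph{Markov operator} of a source sends $\psi:\calB\to\mathbb R$ to the function $(T_\mu\psi)(x)=\Ex[\psi(y)\mid x]$. It maps $1$ to $1$, preserves means, and has norm at most $1$ by Jensen's inequality. The Markov operator of $\mu^{\otimes n}$ is $T_\mu^{\otimes n}$, so that $\ip{f,g}_\mu=\Ex[f\cdot T_\mu^{\otimes n}g]$.

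\begin{defn}[Maximal correlation]
The \emph{maximal correlation} $\rho(\mu)$ is the norm of the restriction of $T_\mu$ to functions of mean zero. Equivalently, it is the maximum of $\ip{\phi,\psi}_\mu$ over $\phi:\calA\to\mathbb R$ and $\psi:\calB\to\mathbb R$ of mean zero and norm at most $1$.
\end{defn}

Call $\mu$ \emph{connected} if the bipartite graph on $\calA\sqcup\calB$ whose edges form the support of $\mu$ is connected. The next fact is standard (cf.\ \cite[Lemma 2.9]{Mos10}).

\begin{fact}\label{fact:gap}
If $\mu$ is connected, then $\rho(\mu)\le1-\alpha(\mu)^2$.
\end{fact}

\begin{proof}
Write $\rho=\rho(\mu)$ and $\alpha=\alpha(\mu)$. We may assume $\rho>0$. Then maximizers $\phi,\psi$ have variance $1$, and $\Ex[(\phi(x)-\psi(y))^2]=2(1-\rho)$. As $\phi$ has variance $1$, some two letters have $\phi$-values at least $\sqrt2$ apart. Join them by a simple path $\Gamma$. It has at most $1/\alpha$ edges, each of probability at least $\alpha$. By Cauchy--Schwarz,
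\[
2\le\Big(\sum_{(x,y)\in\Gamma}|\phi(x)-\psi(y)|\Big)^2\le\frac1\alpha\sum_{(x,y)\in\Gamma}(\phi(x)-\psi(y))^2\le\frac{2(1-\rho)}{\alpha^2}.\qedhere
\]
\end{proof}

\section{Main Technical Lemma and Overview}\label{sec:overview}

Theorem~\ref{thm:main} rests on the following sample bound.

\begin{theorem}\label{thm:main-lemma}
Let $(\calA\times\calB,\mu)$ be a source, let $\calU,\calV$ be finite sets, and let $0<\delta<1$. Put $\alpha=\alpha(\mu)$, $k=|\calU|\cdot|\calV|$ and
\[
n_0=\left\lceil\frac{50\,k^4}{\alpha^8\,\delta^4}\right\rceil.
\]
For all $n$, $f:\calA^n\to\calU$ and $g:\calB^n\to\calV$, there are $\tilde f:\calA^{n_0}\to\calU$ and $\tilde g:\calB^{n_0}\to\calV$ with
\[
\dTV(\nu_{\tilde f,\tilde g},\,\nu_{f,g})\le\delta.
\]
If $\rho=\rho(\mu)<1$, the same holds with $n_0=\lceil50k^4/(\alpha^4(1-\rho)^2\delta^4)\rceil$.
\end{theorem}

\subsection{Proof overview}

Throughout Sections~\ref{sec:resampling}--\ref{sec:seed} we fix integers $n,m\ge1$ and reals $\beta>0$ and $0\le\rho<1$. We call a source \emph{admissible} if all its marginal probabilities are at least $\beta$ and its maximal correlation is at most $\rho$. We set
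\begin{equation}\label{eq:eps}
\eps=\frac{3}{\beta^2(1-\rho)\sqrt m},
\end{equation}
which does not depend on $n$. The proof has three steps.

\begin{description}
\item[Step 1:] \emph{Resampling of strategies.} Using a random seed $\bt$, we turn each function $f$ of $n$ letters into a function $f_\bt$ of $m$ letters (Section~\ref{sec:resampling}).
\item[Step 2:] \emph{Preserving correlations on average.} For every admissible source, the mean of $\ip{f_\bt,g_\bt}_\mu$ over the seed is within $\eps$ of $\ip{f,g}_\mu$ (Section~\ref{sec:average}).
\item[Step 3:] \emph{Fixing the seed.} By further applications of Step 2, the error is $O(\sqrt\eps)$ for a typical seed (Section~\ref{sec:seed}).
\end{description}

\subsection{Decidability of \texorpdfstring{$\ANIS$}{Gap-Non-Int-Sim}}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:main-lemma}]
Compute $n_0=\lceil50k^4/(\alpha^8\delta^4)\rceil$, and go through all pairs $\tilde f:\calA^{n_0}\to\calU$ and $\tilde g:\calB^{n_0}\to\calV$. If some pair has $\dTV(\nu_{\tilde f,\tilde g},\nu)\le2\delta$, output it and answer (i). Otherwise answer (ii). In case (i) such a pair exists, by Theorem~\ref{thm:main-lemma} and the triangle inequality. In case (ii) there is none.

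Since $|\calA|,|\calB|\le1/\alpha$, there are at most $k^{(1/\alpha)^{n_0}}$ pairs, and each is tested in time $\poly(k,n_0,(1/\alpha)^{n_0})$. This gives the first time bound. The second follows by writing $1/\alpha=\exp(\log(1/\alpha))$.
\end{proof}

\section{Resampling of Strategies}\label{sec:resampling}

The first step involves only one player. Let $s$ be a uniform point of $(0,1]$. We view a string $\ba\in\calA^m$ as the step function $\ba(s)=a_{\lceil ms\rceil}$. The distribution of $\ba(s)$ is then the empirical distribution of $\ba$, which we denote by $p_\ba$.

\begin{lem}[Repairing the marginal]\label{lem:repair}
For every $\ba\in\calA^m$ there is a step function $\oa:(0,1]\to\calA$ such that $\oa(s)$ has distribution exactly $\mu_A$, and $\Pr_s[\oa(s)\ne\ba(s)]=\dTV(p_\ba,\mu_A)$.
\end{lem}

\begin{proof}
For each letter $x$ with $p_\ba(x)>\mu_A(x)$, erase $x$ from finitely many intervals of total length $p_\ba(x)-\mu_A(x)$. The erased length is $\dTV(p_\ba,\mu_A)$, which is also the total deficit of the other letters. Divide the erased part among those letters according to their deficits.
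\end{proof}

We fix such a map $\ba\mapsto\oa$ once for each finite probability space, and use it for every source that has this space as a marginal. In particular, we have a map $\bb\mapsto\ob$ for $(\calB,\mu_B)$.

\begin{defn}[Resampling]
A \emph{seed} is a point $\bt\in(0,1]^n$, and $\Ex_\bt$ is the average over a uniform seed. For functions $f$ on $\calA^n$ and $g$ on $\calB^n$, define $f_\bt$ on $\calA^m$ and $g_\bt$ on $\calB^m$ by
\[
f_\bt(\ba)=f\big(\oa(t_1),\dots,\oa(t_n)\big),\qquad g_\bt(\bb)=g\big(\ob(t_1),\dots,\ob(t_n)\big).
\]
\end{defn}

Resampling is a substitution, so $f_\bt$ takes values in the range of $f$, and $(fh)_\bt=f_\bt h_\bt$ for real functions $f,h$ on $\calA^n$. For fixed $\ba$, the letters $\oa(t_i)$ are independent samples from $\mu_A$. Thus, for real $f$,
\begin{equation}\label{eq:exact}
\Ex_\bt[f_\bt(\ba)]=\Ex[f]\qquad\text{for every }\ba\in\calA^m.
\end{equation}

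\section{Preserving Correlations on Average}\label{sec:average}

In the second step, both players resample with the same seed.

\begin{lem}[Average correlation]\label{lem:average}
For every admissible source $(\calA\times\calB,\mu)$, and all $f:\calA^n\to[-1,1]$ and $g:\calB^n\to[-1,1]$,
\[
\Big|\Ex_\bt\,\ip{f_\bt,g_\bt}_\mu-\ip{f,g}_\mu\Big|\le\eps.
\]
\end{lem}

The dependence on $n$ disappears in the following lemma. Its proof uses the Efron--Stein decomposition \cite{ES81}, as in the usual proof that maximal correlation tensorizes (cf.\ \cite{Wit75,Mos10}).

\begin{lem}[Continuity in the source]\label{lem:continuity}
Let $\mu$, $f$ and $g$ be as in Lemma~\ref{lem:average}, and let $\mu'$ be any distribution on $\calA\times\calB$ with the same marginals as $\mu$. Then
\[
\big|\ip{f,g}_{\mu'}-\ip{f,g}_\mu\big|\le\frac{2\,\dTV(\mu',\mu)}{\beta(1-\rho)}.
\]
\end{lem}

\begin{proof}
As the marginals agree, $T_\mu$ and $T_{\mu'}$ act between the same two inner product spaces. Let $S$ and $S'$ be their restrictions to functions of mean zero, so that $\|S\|\le\rho$ and $\|S'\|\le1$. Functions $\phi$ on $\calA$ and $\psi$ on $\calB$ of norm at most $1$ are bounded pointwise by $\beta^{-1/2}$. Taking the maximum over such functions gives
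\[
\|S'-S\|\le\max_{\phi,\psi}\ \sum_{x,y}\big(\mu'(x,y)-\mu(x,y)\big)\phi(x)\psi(y)\le\frac{2\,\dTV(\mu',\mu)}{\beta}.
\]

In each coordinate, split the functions into constants and functions of mean zero. This splits the functions on $\calB^n$, and those on $\calA^n$, into orthogonal summands indexed by the set $I\subseteq[n]$ of mean-zero coordinates. Both $T_\mu^{\otimes n}$ and $T_{\mu'}^{\otimes n}$ map summand $I$ into summand $I$, acting as $S^{\otimes d}$ and $(S')^{\otimes d}$ with $d=|I|$. Changing one factor at a time,
\[
\big\|(S')^{\otimes d}-S^{\otimes d}\big\|=\Big\|\sum_{j=0}^{d-1}S^{\otimes j}\otimes(S'-S)\otimes(S')^{\otimes(d-1-j)}\Big\|\le\sum_{j=0}^{d-1}\rho^j\,\|S'-S\|\le\frac{\|S'-S\|}{1-\rho}.
\]
The norm of a block diagonal operator is the largest norm of a block, so the same bound holds for $\|T_{\mu'}^{\otimes n}-T_\mu^{\otimes n}\|$. The lemma follows since $\|f\|,\|g\|\le1$.
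\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:average}]
For fixed $(\ba,\bb)\in\calA^m\times\calB^m$, let $\mu_{\ba,\bb}$ be the distribution of $(\oa(s),\ob(s))$. Its marginals are exactly $\mu_A$ and $\mu_B$. The pairs $(\oa(t_i),\ob(t_i))$ are independent samples from it, so exchanging the two expectations gives
\begin{equation}\label{eq:swap}
\Ex_\bt\,\ip{f_\bt,g_\bt}_\mu=\Ex_{(\ba,\bb)\sim\mu^{\otimes m}}\ip{f,g}_{\mu_{\ba,\bb}}.
\end{equation}
Let $p_{\ba,\bb}$ be the distribution of $(\ba(s),\bb(s))$, that is, the empirical distribution of the $m$ pairs. By Lemma~\ref{lem:repair}, and because passing to a marginal does not increase $\dTV$,
\[
\dTV(\mu_{\ba,\bb},\mu)\le\dTV(p_\ba,\mu_A)+\dTV(p_\bb,\mu_B)+\dTV(p_{\ba,\bb},\mu)\le3\,\dTV(p_{\ba,\bb},\mu).
\]
Each frequency $p_{\ba,\bb}(x,y)$ has mean $\mu(x,y)$ and variance at most $\mu(x,y)/m$. Hence
\[
\Ex_{\ba,\bb}\big[2\,\dTV(\mu_{\ba,\bb},\mu)\big]\le3\sum_{x,y}\sqrt{\frac{\mu(x,y)}m}\le3\sqrt{\frac{|\calA|\,|\calB|}m}\le\frac3{\beta\sqrt m}.
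\]
Now apply Lemma~\ref{lem:continuity} with $\mu'=\mu_{\ba,\bb}$ inside the expectation in \eqref{eq:swap}.
\end{proof}

\section{Fixing the Seed}\label{sec:seed}

Alice and Bob do not actually share a random seed. The third step therefore moves the absolute value in Lemma~\ref{lem:average} inside the expectation.

\begin{lem}[Correlation for a typical seed]\label{lem:typical}
For every admissible source $(\calA\times\calB,\mu)$, and all $f:\calA^n\to[-1,1]$ and $g:\calB^n\to[-1,1]$,
\[
\Ex_\bt\big|\ip{f_\bt,g_\bt}_\mu-\ip{f,g}_\mu\big|\le3\sqrt\eps.
\]
\end{lem}

Fix such a source, and write $T$ for both $T_\mu^{\otimes n}$ and $T_\mu^{\otimes m}$. We first show that resampling nearly preserves means, and nearly commutes with $T$.

\begin{claim}\label{clm:mean}
Every $w:\calA^n\to[-1,1]$ satisfies $\Ex_\bt\big(\Ex[w_\bt]-\Ex[w]\big)^2\le\eps$.
\end{claim}

\begin{proof}
The source $\mu_A\otimes\mu_A$ has maximal correlation $0$, so it is admissible. Under it, the correlation of a function with itself is the square of its mean. So Lemma~\ref{lem:average} gives $\Ex_\bt\big[(\Ex[w_\bt])^2\big]\le(\Ex[w])^2+\eps$. By \eqref{eq:exact}, the average of $\Ex[w_\bt]$ over $\bt$ is $\Ex[w]$. Its variance is thus at most $\eps$.
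\end{proof}

\begin{claim}\label{clm:commute}
Every $g:\calB^n\to[-1,1]$ satisfies $\Ex_\bt\|T(g_\bt)-(Tg)_\bt\|^2\le3\eps$.
\end{claim}

\begin{proof}
Draw $x\sim\mu_A$, and then draw $y$ and $y'$ independently from $\mu(\cdot\mid x)$. Let $\sigma$ be the distribution of $(y,y')$. For functions $\psi,\psi'$ of any number $r$ of letters,
\[
\ip{\psi,\psi'}_\sigma=\Ex\big[T_\mu^{\otimes r}\psi\cdot T_\mu^{\otimes r}\psi'\big].
\]
Taking $r=1$ shows that $\rho(\sigma)\le\rho^2\le\rho$. Both marginals of $\sigma$ are $\mu_B$, so $\sigma$ is admissible.

Put $h=Tg$, which takes values in $[-1,1]$, and expand the square:
\[
\|T(g_\bt)-h_\bt\|^2=\ip{g_\bt,g_\bt}_\sigma-2\ip{h_\bt,g_\bt}_\mu+\Ex[(h^2)_\bt].
\]
Average over $\bt$, using Lemma~\ref{lem:average} for the first two terms and \eqref{eq:exact} for the third. The result is at most
\[
\ip{g,g}_\sigma-2\ip{h,g}_\mu+\Ex[h^2]+3\eps=\|Tg-h\|^2+3\eps=3\eps.\qedhere
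\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
Let $w=f\cdot Tg$, which takes values in $[-1,1]$. Then $\Ex[w]=\ip{f,g}_\mu$ and $w_\bt=f_\bt\cdot(Tg)_\bt$. So, for every seed,
\[
\ip{f_\bt,g_\bt}_\mu-\ip{f,g}_\mu=\Ex\Big[f_\bt\cdot\big(T(g_\bt)-(Tg)_\bt\big)\Big]+\Big(\Ex[w_\bt]-\Ex[w]\Big).
\]
Since $|f_\bt|\le1$, Cauchy--Schwarz and Claim~\ref{clm:commute} bound the average absolute value of the first term by $\sqrt{3\eps}$. Claim~\ref{clm:mean} bounds that of the second by $\sqrt\eps$. Finally, $\sqrt3+1<3$.
\end{proof}

\section{Putting it all together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:main-lemma}]
Suppose first that $\rho=\rho(\mu)<1$. Then $\mu$ is admissible with $\beta=\alpha$. Take any integer $m\ge50k^4/(\alpha^4(1-\rho)^2\delta^4)$, so that \eqref{eq:eps} gives $\eps\le3\delta^2/(\sqrt{50}\,k^2)\le(2\delta/(3k))^2$.

The probability $\nu_{f,g}(u,v)$ is the correlation of the indicators of $f=u$ and $g=v$. Resampling turns these into the indicators of $f_\bt=u$ and $g_\bt=v$. Summing Lemma~\ref{lem:typical} over the $k$ pairs $(u,v)$, we get
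\[
\Ex_\bt\,\dTV(\nu_{f_\bt,g_\bt},\,\nu_{f,g})\le\frac k2\cdot3\sqrt\eps\le\delta.
\]
So for some seed $\bt$, the functions $\tilde f=f_\bt$ and $\tilde g=g_\bt$ have error at most $\delta$. This proves the last sentence of the theorem. It also proves the rest for connected sources, where $1-\rho\ge\alpha^2$ by Fact~\ref{fact:gap}.

If $\mu$ is not connected, the players have common randomness, as in \cite{GK73}. Both of them know the connected component in which each sample lies, and every component has probability at most $1-\alpha$. So both know the list $W$ of the components of $n_0$ samples, and each value of $W$ has probability at most $(1-\alpha)^{n_0}$.

Partition $(0,1]$ into intervals in two ways: once with lengths given by the distribution of $W$, and once with lengths given by $\nu_{f,g}$. The players output the pair $(u,v)$ whose interval contains the right endpoint of the interval of $W$. At most $k-1$ intervals of the first partition are cut by the second. The error is therefore at most $k(1-\alpha)^{n_0}\le k/(\alpha n_0)\le\delta$.
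\end{proof}

\begin{remark}
The main technical lemma of \cite{GKS16} (their Theorem 3.1) concerns the means and the correlation of $[-1,1]$-valued functions, and its bound is finite when $\rho=\rho(\mu)<1$. It follows as well. Applying Lemma~\ref{lem:typical} to $(f,g)$, $(f,1)$ and $(1,g)$ gives a seed for which the three errors sum to at most $9\sqrt\eps$. This is at most $\delta/3$ for some $m=O(1/(\alpha^4(1-\rho)^2\delta^4))$.
\end{remark}

\section{Open Questions}\label{sec:open}

For a fixed source and fixed output alphabets, we have shown that $O(\delta^{-4})$ samples suffice. What is the best exponent that works for all sources? Step 2 has error of order $m^{-1/2}$, and we do not know whether the square root lost in Step 3 is necessary.

The exhaustive search still takes doubly exponential time in $\poly(1/\delta)$, and the true complexity of $\ANIS$ is not determined here. Our method also says nothing about deciding the problem with no gap.

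Finally, resampling makes sense for any number of players, since each repairs only his or her own marginal. Lemma~\ref{lem:continuity}, however, is a statement about bilinear forms. For which sources shared by three or more players does it have an analogue?

\end{document}
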